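\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sJ}{\mathsf{J}}

\begin{document}

\title[Stable shock formation for viscous relativistic fluids]{Stable shock formation from small data for the M\"uller-Israel-Stewart equations of relativistic viscous fluids}
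\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the M\"uller-Israel-Stewart equations with bulk viscosity form shocks in $3+1$ dimensions, without symmetry and from small data. Arbitrarily close to an equilibrium in $C^1$ there is an open set of smooth, compactly supported perturbations whose solutions stay near the equilibrium, hence strictly causal, while the expansion scalar blows up like $(T-t)^{-1}$. This holds for all smooth constitutive relations outside one explicit family, for which such shocks do not exist. We also treat zero baryon density and the relativistic Euler equations with vorticity and entropy. The proofs rest on a stable shock formation theorem for general symmetric hyperbolic systems in any dimension whose fastest characteristic speed is simple and genuinely nonlinear.
\end{abstract}

\section{Introduction}

The M\"uller-Israel-Stewart theory \cite{Muller,IS} is a standard description of dissipation in relativistic fluids, used for the quark-gluon plasma and for neutron star mergers. It treats the viscous stress as an independent unknown that obeys a relaxation law. When bulk viscosity is the only dissipative effect, the equations are causal and locally well-posed under natural conditions \cite{BDN}. Relaxation damps sound waves but does not smooth them, so singularities may still form.

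Disconzi, Hoang and Radosz \cite{DHR} showed by a virial argument that certain localized data with large velocities lead to breakdown in finite time. Their theorem leaves two alternatives: either the $C^1$ norm blows up, or the solution leaves every compact set of physical states, for instance by becoming acausal. It needs global hypotheses on the constitutive functions and does not cover zero baryon density. They ask about the nature of the breakdown and about small perturbations. Bemfica \cite{Bemfica} later obtained bounded solutions with gradient blow-up for barotropic fluids in plane symmetry. He applied a one-dimensional theorem of B\"arlin \cite{Barlin}, which extends the work of John \cite{John}. These solutions are not localized in $\R^3$, and the method does not give stability under three-dimensional perturbations.

Without symmetry, shock formation was first proved by Alinhac \cite{Alinhac99} for quasilinear wave equations and by Christodoulou \cite{Christodoulou} for irrotational isentropic relativistic fluids; see \cite{KWYY} for recent progress on irrotational flows. For the non-relativistic Euler equations, vorticity and entropy were included by Luk and Speck \cite{LS18,LS24} and by Buckmaster, Shkoller and Vicol \cite{BSV}; see also \cite{SV}, and \cite{Chen} for frictional damping. Speck \cite{SpeckMulti,SpeckTransport} treated systems in which a scalar wave or transport equation is coupled to a second subsystem. All of these proofs use the particular structure of the equations. For the relativistic Euler equations with vorticity and entropy, the question is discussed in \cite{AS} and posed as Problem~A in \cite{Disconzi}. We know of no earlier result of this kind for a viscous relativistic fluid, or for general symmetric hyperbolic systems.

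\begin{quotation}
\textbf{Main result (see Theorem \ref{T:main} for a precise statement):}
Fix a strictly causal equilibrium of the M\"uller-Israel-Stewart equations with bulk viscosity. Unless the constitutive relations have one explicit form near it, there is an open set of smooth localized perturbations, as small as desired in $C^1$, whose solutions form a shock. These solutions remain uniformly close to the equilibrium until their gradient blows up.
\end{quotation}

Section \ref{S:setting} contains the definitions, the statements and a discussion of their scope. Shock formation is proved in Section \ref{S:proof}. The exceptional constitutive relations are treated in Section \ref{S:exceptional}.

\section{Setting and statement of the results}\label{S:setting}

\subsection{The equations of motion}

\begin{notation}
We work in Minkowski space with metric $g=\operatorname{diag}(-1,1,1,1)$ and $t=x^0$. Greek indices are space-time indices, $j$ is a spatial index, and repeated indices are summed. We split $x=(x^1,y)$ and use the index $a$ for the components of $y$. The four-velocity is $u=(\sqrt{1+|\mathbf u|^2},\mathbf u)$, and $\Delta^{\alpha\beta}=g^{\alpha\beta}+u^\alpha u^\beta$. The open ball of radius $R$ about the origin is $B_R$.
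\end{notation}

Let $\rho$ be the energy density, $n$ the baryon density and $\Pi$ the bulk viscous pressure. The pressure $p$ and the coefficients $\zeta,\tau_0,\lambda$ are smooth functions of $(\rho,n)$ on an open subset of $(0,\infty)^2$, with $\tau_0>0$. Put $q=p+\Pi$ and $e=\rho+q$. The equations of \cite{DHR} are
\begin{equation}\label{E:MIS}
\begin{aligned}
u^\alpha\del_\alpha\rho+e\,\del_\alpha u^\alpha&=0, &
\tau_0u^\alpha\del_\alpha\Pi+\Pi+\lambda\Pi^2+\zeta\del_\alpha u^\alpha&=0,\\
u^\alpha\del_\alpha n+n\,\del_\alpha u^\alpha&=0, &
e\,u^\beta\del_\beta u^\alpha+\Delta^{\alpha\beta}\del_\beta q&=0.
\end{aligned}
\end{equation}
In terms of the state $s=(\rho,n,\Pi)$ they take the form
\begin{equation}\label{E:fluid}
u^\alpha\del_\alpha s+(\del_\alpha u^\alpha)\cT(s)=S(s),\qquad
e(s)\,u^\beta\del_\beta u^\alpha+\Delta^{\alpha\beta}\del_\beta q(s)=0,
\end{equation}
where $\cT=e\del_\rho+n\del_n+(\zeta/\tau_0)\del_\Pi$ is a vector field on the space of states. Two other models have the form \eqref{E:fluid}. At \emph{zero baryon density} one drops $n$ and its equation, so that $s=(\rho,\Pi)$. The \emph{relativistic Euler equations} have $s=(\rho,n)$, $q=p$, $\cT=e\del_\rho+n\del_n$ and $S=0$. In each case the unknown is $U=(s,\mathbf u)$.

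\subsection{Physical states and genuine nonlinearity}
Define
\[
c_s^2=\frac{\cT q}{e},\qquad G=\cT(c_s^2)+2c_s^2(1-c_s^2).
\]
Here $c_s$ is the sound speed. By Lemma \ref{L:fluid} below, sound waves are genuinely nonlinear exactly where $G\ne0$.

\begin{definition}
The set of \emph{physical states} is $\cP=\{s: e>0,\ 0<c_s^2<1\}$. An \emph{equilibrium} is a constant $\bar U=(\bar s,0)$ with $\bar s\in\cP$ and with $\bar\Pi=0$ in the viscous models. It is \emph{exceptional} if $G$ vanishes identically near $\bar s$.
\end{definition}

\begin{proposition}\label{P:exceptional}
An equilibrium of \eqref{E:MIS} is exceptional if and only if, near $(\bar\rho,\bar n)$,
\begin{equation}\label{E:exceptional}
p=\frac{\rho}{1+Kn^2}+p_*(n),\qquad \frac{\zeta}{\tau_0}=-n\,\del_np
\end{equation}
for some constant $K>0$ and some function $p_*$. At zero baryon density, no equilibrium with $\zeta(\bar\rho)\neq0$ is exceptional.
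\end{proposition}

\begin{proof}
Put $\mathsf a=\del_\rho p$ and $\mathsf b=n\del_np+\zeta/\tau_0$. Then $c_s^2=\mathsf a+\mathsf b/e$ and $\cT e=(1+\mathsf a)e+\mathsf b$, so
\begin{equation}\label{E:G}
G=e\,\del_\rho\mathsf a+\big[n\del_n\mathsf a+\del_\rho\mathsf b+2\mathsf a(1-\mathsf a)\big]+\frac{n\del_n\mathsf b+\mathsf b(1-5\mathsf a)}{e}-\frac{3\mathsf b^2}{e^2}.
\end{equation}
We may use $(\rho,n,e)$ as coordinates. Hence $G$ vanishes on an open set if and only if
\begin{equation}\label{E:degenerate}
\mathsf b=0,\qquad \del_\rho\mathsf a=0,\qquad n\del_n\mathsf a=-2\mathsf a(1-\mathsf a)
\end{equation}
there. In that case $\mathsf a=c_s^2\in(0,1)$, and integration gives \eqref{E:exceptional}. Conversely, \eqref{E:exceptional} implies \eqref{E:degenerate}. At zero baryon density, \eqref{E:G} holds without the $n$-derivatives and with $\mathsf b=\zeta/\tau_0$.
\end{proof}

\subsection{Shocks}
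Consider a system
\begin{equation}\label{E:general}
A^\alpha(U)\del_\alpha U=F(U)
\end{equation}
on $\R^{1+d}$, $d\ge2$, for $N\ge2$ unknowns. The coefficients are smooth on an open set of states, the $A^\alpha$ are symmetric, and $A^0$ is positive definite. Let $\Lambda(U,\xi)$ be the largest eigenvalue of $(A^0)^{-1}A^j\xi_j$. Lemma \ref{L:fluid} puts \eqref{E:fluid} in this form on $\cP\times\R^3$.

\begin{definition}\label{D:shock}
A smooth solution $U$ on $[0,T)\times\R^d$ \emph{forms a shock at time $T$} if it takes values in a compact set of states, and there are an open ball $\mathcal B$ and functions $\sW,\Phi$ of $(t,\theta,y)$, of class $C^2$ on $[0,T]\times\R^d$, with the following properties. Write $\mathcal D=\{(t,\theta,y):(\Phi,y)\in\mathcal B\}$.
\begin{enumerate}
\item[(S1)] $\del U$ is bounded outside $\mathcal B$, and $\|\del U(t)\|_{L^\infty}$ is comparable to $(T-t)^{-1}$ for $t$ near $T$.
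\item[(S2)] For $t<T$, the map $\theta\mapsto\Phi$ is an increasing diffeomorphism of $\R$, and in $\mathcal D$
\[
U(t,\Phi,y)=\sW,\qquad \del_t\Phi=\Lambda\big(\sW,(1,-\nabla_y\Phi)\big).
\]
\item[(S3)] $\del_\theta\Phi$ vanishes somewhere in $\mathcal D\cap\{t=T\}$, and $\del_t\del_\theta\Phi<0$ at every such point.
\end{enumerate}
\end{definition}

Thus the characteristic hypersurfaces $x^1=\Phi(t,\theta,y)$ collapse onto each other, while the solution stays regular in the coordinates $(t,\theta,y)$. For a fluid, the compactness requirement means that $e$, $c_s$ and $1-c_s$ stay bounded away from zero up to time $T$.

We call a set of smooth data \emph{open} if it is open in the $H^m$ norm for some integer $m$.

\subsection{Statement of the results}

\begin{theorem}[Stable shock formation from small data]\label{T:main}
Let $\bar U$ be an equilibrium of \eqref{E:MIS}.

1) Suppose that $\bar U$ is not exceptional, and let $R_0,\eps>0$. There is a nonempty open set $\mathcal O\subset\bar U+C_c^\infty(B_{R_0})$ such that every $\mathring U\in\mathcal O$ satisfies $\|\mathring U-\bar U\|_{C^1}<\eps$, and its solution forms a shock at a time $T<\eps$. Moreover,
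\[
\sup_{[0,T)\times\R^3}|U-\bar U|<\eps,
\]
and $\|\del_\alpha u^\alpha(t)\|_{L^\infty}$ is comparable to $(T-t)^{-1}$ for $t$ near $T$.

2) Suppose that $\bar U$ is exceptional. Then there is an $\eps>0$ such that no solution with $|U-\bar U|<\eps$ forms a shock.
\end{theorem}

Under the hypotheses of \cite{DHR}, the exceptional case disappears once large data are allowed. The hypothesis on $\zeta/\tau_0$ below follows from their assumption (A4).

\begin{theorem}[Shock formation for every equilibrium]\label{T:large}
Suppose that the constitutive functions are defined on $(0,\infty)^2$, and that $\sup_{\rho>0}|\zeta/\tau_0|<\infty$ for almost every $n$. For every equilibrium $\bar U$ of \eqref{E:MIS} and every $R_0>0$, there is a nonempty open subset of $\bar U+C_c^\infty(B_{R_0})$ whose solutions form a shock.
\end{theorem}

\begin{theorem}[Zero baryon density and perfect fluids]\label{T:Euler}
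Theorem \ref{T:main} also holds at zero baryon density and for the relativistic Euler equations.
\end{theorem}

The method does not depend on the fluid structure.

\begin{theorem}[Stable shock formation for symmetric hyperbolic systems]\label{T:general}
Consider \eqref{E:general} near a state $\bar U$ with $F(\bar U)=0$. Suppose that the eigenvalue $\Lambda(\bar U,e_1)$ is simple, with eigenvector $r$ normalized by $r^TA^0(\bar U)r=1$, and that
\[
\kappa:=\del_U\Lambda(\bar U,e_1)[r]\ne0 .
\]
Put $\gamma=-r^T\del_UF(\bar U)[r]$. Let $\sigma_0(z,y)\in C_c^\infty(\R^d)$ satisfy $\nu:=\max(-\kappa\del_z\sigma_0)>\max(\gamma,0)$, and define $T_0$ by $\nu\int_0^{T_0}\exp(-\gamma t)\,dt=1$. For every small $\delta>0$ there is a nonempty open subset of $\bar U+C_c^\infty(\R^d)$ whose elements satisfy
\[
\mathring U=\bar U+\delta\sigma_0(x^1/\delta,y)\,r+O(\delta^{3/2})\quad\text{in }L^\infty,
\]
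and whose solutions obey $|U-\bar U|\le C\delta$ and form a shock at a time $T=T_0+O(\delta^{1/2})$.
\end{theorem}

No non-degeneracy of the maximum of $-\kappa\del_z\sigma_0$ is assumed. The other characteristic speeds may have arbitrary and variable multiplicities.

\subsection{Physical and mathematical significance of the results}

Theorems \ref{T:main}--\ref{T:Euler} show that a true singularity occurs while the fluid is strictly causal, that small data suffice, and that baryon density is not needed. Since the sets of data are open, they contain flows with nonzero vorticity and no symmetry. Theorem \ref{T:Euler} thus gives open sets of the kind requested in \cite[Problem A]{Disconzi}.

Smallness in $C^1$ is a multidimensional effect. For \eqref{E:MIS}, Lemma \ref{L:fluid} gives $\gamma=\zeta/(2\tau_0^2c_s^2e)$. To leading order, the condition $\nu>\gamma$ of Theorem \ref{T:general} then reads
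\[
\max\,(-G\,\operatorname{div}\mathbf u)>\frac{\zeta}{\tau_0^2\,e}.
\]
So a pulse with a flat front must exceed a threshold set by the viscosity. We use converging fronts instead. Their amplitude grows like the inverse distance to the focus, which is not integrable in time, and this overcomes any damping rate. Converging waves also appear in \cite{JMR,MiaoYu}.

The proof borrows several ideas. Coordinates adapted to the characteristics go back to \cite{Alinhac99,Christodoulou}. Christodoulou introduced the scheme in which the top-order energy blows up at a rate independent of the number of derivatives, and lower orders are recovered by descent. Slower waves are controlled through their flux across the characteristics, as in \cite{LS18,SpeckMulti}. We avoid a loss of derivatives with Alinhac's good unknown \cite{Alinhac89}, and we use data with bounded time derivatives, as in \cite{BK}. The new point is that these ideas close in first-order form for a general system. The commutators whose size depends on the number of derivatives act, up to a small error, only on the slower waves, where the flux absorbs them. Since we also commute with $\del_t$, the descent is just integration in time.

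The results have limits. By local well-posedness, $C^1$ cannot be replaced in Theorem \ref{T:main} by a Sobolev norm of order greater than $5/2$ while keeping $T<\eps$. We do not decide whether data that are small in such a norm can break down after a long time. Part 2) excludes only shocks in the sense of Definition \ref{D:shock}. Our open sets are small, and $m$ is not optimized. Shear viscosity and heat conduction are not treated.

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

We use the standard local theory of symmetric hyperbolic systems \cite{Kato,Majda}. Smooth compactly supported perturbations of a constant state have unique smooth local solutions, which propagate at finite speed. A solution continues as long as its gradient is bounded and its values stay in a compact set of states. On a compact interval of existence, it depends continuously on the data in $H^m$ for $m>d/2+1$.

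The main goal of this section is Theorem \ref{T:normal}, which concerns systems in a normal form. For $V\in\R^N$ write $V=(V_1,V')$ with $V'\in\R^{N-1}$. Let $\sJ=\operatorname{diag}(0,-1,\dots,-1)$, and consider
\begin{equation}\label{E:normal}
A^0\del_tU+A^1\del_1U+A^a\del_aU=F+\delta H(t,x^1/\delta,y)\,e_1,\qquad 0\le t\le T_1 .
\end{equation}
The force $H$ will serve only to construct initial data.

\begin{assumption}\label{A:normal}
The functions $A^\alpha$ and $F$ depend on $(t,y,U)\in[0,T_1]\times\R^{d-1}\times\{|U|\le r_0\}$, and they are bounded together with all their derivatives. The $A^\alpha$ are symmetric, and $A^0$ is uniformly positive definite. At $U=0$,
\[
A^1=\sJ,\qquad A^0_{11}=1,\qquad F=0 .
\]
Finally, $H\in C_c^\infty([0,T_1]\times\R^d)$.
\end{assumption}

Setting $U=\delta w(t,z,y)$ with $z=x^1/\delta$, we obtain
\begin{equation}\label{E:scaled}
A^0w_t+A^aw_a+(\delta^{-1}\sJ+A^z)w_z=f,
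\end{equation}
where $A^z=\delta^{-1}(A^1-\sJ)$ and $f=\delta^{-1}F+He_1$. The functions $A^0,A^a,A^z,f$ are smooth in $(\delta,t,z,y,w)$ up to $\delta=0$. Define, at $U=0$,
\[
v^a=A^a_{11},\qquad \kappa=\del_{U_1}A^1_{11},\qquad \gamma=-\del_{U_1}F_1,\qquad L=\del_t+v^a\del_a .
\]
The formal limit of \eqref{E:scaled} is $w=\sigma e_1$ with $L\sigma+\kappa\sigma\sigma_z+\gamma\sigma=H$. Given $\sigma_0\in C_c^\infty(\R^d)$, we write this equation in Lagrangian form, for functions of $(t,\theta,y)$:
\begin{equation}\label{E:limit}
L\Sigma+\gamma\Sigma=H(t,\phi^0,y),\qquad L\phi^0=\kappa\Sigma,\qquad(\Sigma,\phi^0)|_{t=0}=(\sigma_0,\theta).
\end{equation}
These are globally Lipschitz ordinary differential equations along the integral curves of $L$, which we call rays. Hence $\Psi^0=(\Sigma e_1,\phi^0-\theta)$ is smooth and compactly supported on all of $[0,T_1]\times\R^d$. Put $\mu^0=\del_\theta\phi^0$. We assume that, for some $c_0\in(0,1/4]$,
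\begin{equation}\label{E:transversal}
L\mu^0\le-2c_0\quad\text{wherever}\quad\mu^0\le2c_0 .
\end{equation}
If $\mu^0>0$ everywhere, we take $c_0<\frac12\min\mu^0$, and the condition is empty. The condition also holds if $H=0$ and $\kappa$ never vanishes. Indeed, $L\mu^0=\kappa\Sigma_\theta$ then keeps its sign along each ray, so it is negative on the compact set $\{\mu^0\le1/2\}$.

Let $\cH(\delta,t,y,w,\varpi)$ be the largest eigenvalue of $(A^0)^{-1}(\delta^{-1}\sJ+A^z-\varpi_aA^a)$. Given a solution $w$, we define $\phi(t,\theta,y)$ by the eikonal equation
\begin{equation}\label{E:eikonal}
\phi_t=\cH(\delta,t,y,W,\nabla_y\phi),\qquad W=w(t,\phi,y),\qquad\phi|_{t=0}=\theta,
\end{equation}
and put
\[
\mu=\phi_\theta,\qquad\mu_*(t)=\min\mu(t,\cdot),\qquad\Psi=(W,\phi-\theta),\qquad Z=(\del_t,\del_\theta,\nabla_y).
\]
The $C^k$ norms of $\Psi$ include time derivatives.

\begin{theorem}\label{T:normal}
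Suppose that Assumption \ref{A:normal} and \eqref{E:transversal} hold. There is a $k_0$ such that for every $k\ge k_0$ and $M>0$ there are $\delta_0,C>0$ with the following property. Let $m=2k-2$ and $0<\delta\le\delta_0$. Let $w(0)\in C_c^\infty(\R^d)$ satisfy
\begin{equation}\label{E:data}
\sum_{|I|\le m}\|\del^Iw(0)\|_{L^2}<M,\qquad\|w(0)-\sigma_0e_1\|_{C^k(\R^d)}<M\delta^{1/2},
\end{equation}
where $\del=(\del_t,\del_z,\nabla_y)$ and time derivatives are computed from \eqref{E:scaled}. Then there is a $T\in(0,T_1]$ such that $w$ and $\phi$ are smooth and $\mu>0$ on $[0,T)$, the function $\Psi$ is $C^k$ up to $t=T$, and
\begin{equation}\label{E:close}
\|\Psi-\Psi^0\|_{C^k([0,T]\times\R^d)}\le C\delta^{1/2}.
\end{equation}
Moreover:
\begin{enumerate}
\item If $\mu^0>0$ everywhere, then $T=T_1$, the solution is smooth up to $T_1$, and $\sum_{|I|\le m}\|\del^Iw(T_1)\|_{L^2}\le C$.
\item If $\mu^0$ first vanishes at a time $T_0<T_1$, then $|T-T_0|\le C\delta^{1/2}$ and $C^{-1}(T-t)\le\mu_*(t)\le C(T-t)$. Wherever $\mu\le c_0$, we have $L\mu\le-c_0$ and $\kappa\Sigma_\theta\le-2c_0$.
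\end{enumerate}
\end{theorem}

In the proof, $C_0$ denotes constants that depend only on the coefficients, $T_1$, $H$, $\sigma_0$ and $c_0$. \emph{They do not depend on $k$ or $M$.} Constants $C$, and those implicit in $O(\cdot)$, may also depend on $k$ and $M$. No constant depends on $\delta$ or $T$, and $\delta$ is small in terms of $k$ and $M$. We take $k\ge d+4$. For each $\delta$, the function $\Psi$ has compact spatial support, so integrations by parts produce no boundary terms.

We begin with the structure of the equations in the coordinates $(t,\theta,y)$.

\begin{lemma}\label{L:eigen}
For $(w,\varpi)$ in a bounded set and $\delta$ small, the eigenvalue $\cH$ is simple and has an eigenvector $(1,\delta b)$. The functions $\cH$ and $b$ are smooth up to $\delta=0$, with bounded derivatives. Moreover, $\cH(\delta,t,y,0,0)=0$ and
\[
\cH|_{\delta=0}=\kappa w_1-v^a\varpi_a+\kappa'(t,y)\cdot w'
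\]
for some function $\kappa'$ with bounded derivatives.
\end{lemma}

\begin{proof}
The number $\delta\cH$ is the largest eigenvalue of $(A^0)^{-1}(\sJ+\delta A^z-\delta\varpi_aA^a)$. At $\delta=0$ this eigenvalue is $0$, with eigenvector $e_1$. By the min-max principle, the other eigenvalues are then at most $-1/\|A^0\|$. So the eigenvalue and eigenvector are smooth, with uniform bounds. The derivative of the eigenvalue at $\delta=0$ is $(A^z-\varpi_aA^a)_{11}$, which gives the formula. When $w=0$ and $\varpi=0$, the matrix is $(A^0)^{-1}\sJ$ for every $\delta$.
\end{proof}

Introduce
\begin{gather*}
Y=A^0W_t+A^aW_a-f,\qquad Q=W_\theta/\mu,\\
D=A^z-\phi_tA^0-\phi_aA^a,\qquad B=\delta^{-1}\sJ+D .
\end{gather*}
Where $\mu>0$, the chain rule turns \eqref{E:scaled} into
\begin{equation}\label{E:geometric}
\mu Y+BW_\theta=0,\qquad\text{that is,}\qquad BQ=-Y .
\end{equation}
By \eqref{E:eikonal}, the symmetric matrix $B$ annihilates $(1,\delta b)$. Hence $Y$ is orthogonal to this vector. We also take the first row of $B(1,\delta b)=0$ and the last $N-1$ rows of \eqref{E:geometric}. This gives three exact identities:
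\begin{equation}\label{E:structure}
Y_1=-\delta\,b\cdot Y',\qquad D_{11}=-\delta\,(De_1)'\cdot b,\qquad W'_\theta=\delta\big(\mu Y'+(DW_\theta)'\big).
\end{equation}

We will repeatedly use the following product rule. If $\Gamma$ is a smooth function of $(\delta,t,\theta,y,\Psi,Z\Psi)$, then $Z^I\Gamma$ is a sum of derivatives of $\Gamma$ multiplied by products $Z^{I_1}\Psi\cdots Z^{I_i}\Psi$, with $\sum(|I_l|-1)\le|I|$. \emph{At most one factor has order greater than $|I|/2+1$.} Define
\[
X_i(t)=\sum_{|I|\le i}\|Z^I\Psi(t)\|_{L^2(\R^d)} .
\]

The next lemma shows that uniform bounds force closeness to the limit.

\begin{lemma}\label{L:close}
Suppose that \eqref{E:data} holds, and that $\mu>0$ and $X_{k+d+2}\le K$ on $[0,T']$, where $0\le T'\le T_1$. If $\delta$ is small in terms of $K$, then on $[0,T']\times\R^d$
\[
\|\Psi\|_{C^{k+2}}\le C_K,\qquad\|\Psi-\Psi^0\|_{C^k}\le C_K\delta^{1/2},
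\]
where $C_K$ depends on $K$, $k$ and $M$.
\end{lemma}

\begin{proof}
The first bound is the Sobolev embedding. The third identity in \eqref{E:structure} and the product rule give $\|\del_\theta Z^IW'\|_{L^2}\le C_K\delta$ for $|I|\le k+d+1$. For $|I|\le k+1$ it follows that
\[
\sup_\theta\|Z^IW'\|_{H^d_y}^2\le2\|Z^IW'\|_{L^2_\theta H^d_y}\|\del_\theta Z^IW'\|_{L^2_\theta H^d_y}\le C_K\delta .
\]
Thus $\|W'\|_{C^{k+1}}\le C_K\delta^{1/2}$. Insert this in the first identity of \eqref{E:structure} and in \eqref{E:eikonal}, using Lemma \ref{L:eigen}. We find that
\[
LW_1+\gamma W_1-H(t,\phi,y)\qquad\text{and}\qquad L\phi-\kappa W_1
\]
are at most $C_K\delta^{1/2}$ in $C^k$. Hence $(W_1-\Sigma,\phi-\phi^0)$ solves a linear system along the rays, with coefficients bounded in $C^k$. Its source and its data are at most $C_K\delta^{1/2}$ in $C^k$. Gr\"onwall's inequality bounds its spatial derivatives, and the system itself then bounds its time derivatives.
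\end{proof}

We turn to the top-order estimate. Fix $\eta\in(0,1]$, independent of $k$, so small that $\|\Psi-\Psi^0\|_{C^2}\le\eta$ implies $|\mu-\mu^0|\le c_0$ and $|L\mu-L\mu^0|\le c_0$. In Lemma \ref{L:good} and Proposition \ref{P:energy} we assume that, on an interval $[0,T)$,
\begin{equation}\label{E:bootstrap}
\mu>0,\qquad\|\Psi-\Psi^0\|_{C^k}\le\eta .
\end{equation}
Then $\|\Psi\|_{C^2}\le C_0$ and $\|\Psi\|_{C^k}\le C$. Since $m/2+1=k$, all factors but one in the product rule are bounded when $|I|\le m$. There is also a $\Theta\le C_0$ such that $\mu\ge1/2$ for $|\theta|\ge\Theta$.

Fix $\chi(\theta,y)\in C_c^\infty$, equal to $1$ at all points where $H(t,\phi,y)$ can be nonzero, and set
\[
\fh^2=\sum_{|I|=m}|Z^IW|^2,\qquad
\ell^2=\chi^2+\sum_{|I|\le m-1}|Z^IW|^2+\sum_{|I|\le m}|Z^I(\phi-\theta)|^2 .
\]
For $|I|=m$, the good unknown is $V_I=Z^IW-(Z^I\phi)Q$. Let
\[
\cL=\mu(A^0\del_t+A^a\del_a)+B\del_\theta .
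\]

\begin{lemma}\label{L:good}
For $|I|=m$,
\begin{equation}\label{E:good}
\cL V_I=-(Z^I\phi)\,\cL Q-\big(\del_WD[Z^IW]\big)W_\theta-N_I+O(\mu\fh+\ell),
\end{equation}
where $\del_WD$ is taken at fixed $\phi_t$ and $\nabla_y\phi$, and
\[
|\cL Q|\le C_0/\mu,\qquad|N_I|\le C(\fh+\ell),\qquad|(N_I)_1|\le C\delta(\fh+\ell).
\]
\end{lemma}

\begin{proof}
Write $\dot W=Z^IW$ and $\dot\phi=Z^I\phi$. Apply $Z^I$ to \eqref{E:geometric}, noting that $ZB=ZD$. The Leibniz terms in which exactly one derivative falls on $\mu$ or on $B$ form
\[
N_I=\sum_{K\le I,\ |K|=1}\binom IK\big(Z^K\mu\,Z^{I-K}Y+Z^KD\,Z^{I-K}W_\theta\big).
\]
The terms with $2\le|K|\le m-1$ contain at most $m-1$ derivatives of $W$ and at most $m$ derivatives of $\phi$. They are therefore $O(\ell)$. For $K=0$ and $K=I$ we use
\begin{align*}
Z^IY&=A^0\dot W_t+A^a\dot W_a+O(\fh+\ell),\\
(Z^ID)W_\theta&=\big(\del_WD[\dot W]-\dot\phi_tA^0-\dot\phi_aA^a\big)W_\theta+O(\ell).
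\end{align*}
Adding all the terms, we obtain
\[
\cL\dot W+\dot\phi_\theta Y-(\dot\phi_tA^0+\dot\phi_aA^a)W_\theta+\big(\del_WD[\dot W]\big)W_\theta+N_I=O(\mu\fh+\ell).
\]
On the other hand, $\mu Q=W_\theta$ and $BQ=-Y$ give
\[
\cL(\dot\phi Q)=\dot\phi\,\cL Q+(\dot\phi_tA^0+\dot\phi_aA^a)W_\theta-\dot\phi_\theta Y .
\]
This proves \eqref{E:good}. All terms with $m+1$ derivatives of $\phi$ have been absorbed in $\cL V_I$.

Differentiating $BQ=-Y$ gives $BQ_\theta=-Y_\theta-D_\theta Q$. Also, $\mu ZQ=ZW_\theta-QZ\mu$. These expressions involve at most two derivatives of $\Psi$, so $|\cL Q|\le C_0/\mu$.

The bound on $N_I$ follows from the product rule. Its first component is a linear combination of the terms
\[
Z^K\mu\,Z^{I-K}Y_1,\qquad Z^KD_{11}\,Z^{I-K}\del_\theta W_1,\qquad Z^K(De_1)'\cdot Z^{I-K}W'_\theta,
\]
with $|K|=1$. By the three identities \eqref{E:structure}, in that order, each is $O(\delta(\fh+\ell))$.
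\end{proof}

Fix a smooth weight $\omega(\theta)$ with $1\le\omega\le C_0$ and $0\le\omega_\theta\le C_0$, such that $\omega_\theta\ge1$ for $|\theta|\le\Theta$. Define
\[
\fe=\mu\sum_{|I|=m}V_I^TA^0V_I+\frac{\ell^2}{\mu},\qquad\cE(t)=\int_{\R^d}\omega\,\fe\,d\theta\,dy .
\]
Write $|V|^2=\sum|V_I|^2$ and $|V'|^2=\sum|V_I'|^2$. Since $\fh\le|V|+C_0\ell/\mu$,
\begin{equation}\label{E:coercive}
\mu|V|^2+\mu\fh^2+\ell^2/\mu\le C_0\fe .
\end{equation}

\begin{proposition}\label{P:energy}
For $\delta$ small,
\[
\frac{d\cE}{dt}\le\Big(\frac{C_0}{\mu_*(t)}+C\Big)\cE .
\]
\end{proposition}

\begin{proof}
By symmetry of the matrices,
\begin{align*}
&\del_t(\mu V_I^TA^0V_I)+\del_a(\mu V_I^TA^aV_I)+\del_\theta(V_I^TBV_I)\\
&\qquad=2V_I^T\cL V_I+V_I^T\big(\del_t(\mu A^0)+\del_a(\mu A^a)+\del_\theta D\big)V_I .
\end{align*}
The last matrix is bounded by $C_0$, and $-V_I^TBV_I\ge\delta^{-1}|V_I'|^2-C_0|V_I|^2$. Multiply by $\omega$, integrate, and sum over $I$. The first two terms on the right of \eqref{E:good} involve only the multi-index $I$. So the Cauchy-Schwarz inequality sums them with a constant independent of $m$. We get
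\begin{align*}
&\frac d{dt}\int\omega\mu\sum_IV_I^TA^0V_I+\frac1\delta\int\omega_\theta|V'|^2\\
&\qquad\le\int C_0|V|\Big(|V|+\fh+\frac\ell\mu\Big)+C|V|(\mu\fh+\ell)+C(|V'|+\delta|V|)(\fh+\ell).
\end{align*}
By \eqref{E:coercive}, every term in the integrand except $C|V'|\fh$ is at most $(C_0+C\delta)\fe/\mu+C\fe$. For $|\theta|\ge\Theta$, the remaining term is at most $C\fe$, since $\mu\ge1/2$. For $|\theta|\le\Theta$,
\[
C|V'|\fh\le\delta^{-1}\omega_\theta|V'|^2+C\delta\,\fe/\mu ,
\]
and the first term is absorbed on the left.

We next treat $\ell^2/\mu$. Let $\psi$ range over $\chi$ and the components of $Z^I\Psi$ with $|I|\le m-1$. The derivatives $\psi_t$ are zero or distinct terms of $\fh$ and $\ell$, so $\sum\psi_t^2\le\fh^2+\ell^2$. Hence
\[
\sum\del_t\Big(\frac{\psi^2}\mu\Big)\le\frac{2\ell(\fh+\ell)}\mu+C_0\frac{\ell^2}{\mu^2}\le C_0\frac{\fe}\mu .
\]
Finally, let $\psi=Z^I\phi$ with $|I|=m$. Differentiating \eqref{E:eikonal} and using $\cH(\delta,t,y,0,0)=0$, we find
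\[
\psi_t=\del_{\varpi_a}\cH\,\psi_a+\del_w\cH\cdot Z^IW+O(\ell).
\]
Therefore
\[
\del_t\Big(\frac{\psi^2}\mu\Big)-\del_a\Big(\del_{\varpi_a}\cH\,\frac{\psi^2}\mu\Big)\le C_0\frac{\psi^2}{\mu^2}+C_0\frac{|\psi||Z^IW|}\mu+C\frac{|\psi|\ell}\mu .
\]
The sum of the right-hand sides over $I$ is at most $C_0\fe/\mu+C\fe$. The $y$-divergence integrates to zero against $\omega(\theta)$. It remains to take $\delta$ so small that $C\delta\le1$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{T:normal}:}
We first bound the data. At $t=0$ we have $\phi=\theta$. Use \eqref{E:eikonal} and induction on the number of time derivatives. Each $Z^I\Psi(0)$ is then bounded by a sum of products of one or more factors $\del^Kw(0)$, of total order at most $|I|$. By \eqref{E:data} and the Sobolev embedding, the factors of order at most $m/2$ are bounded. Hence $X_m(0)\le C$. Lemma \ref{L:close} with $T'=0$ shows that \eqref{E:bootstrap} holds strictly at $t=0$, and then $\cE(0)\le C$.

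The scalar equation \eqref{E:eikonal} is locally solvable by characteristics. Let $[0,T)$, with $0<T\le T_1$, be the maximal interval on which $w$ and $\phi$ are smooth and \eqref{E:bootstrap} holds. Wherever $\mu\le c_0$ we have $\mu^0\le2c_0$, so $L\mu\le-c_0$ by \eqref{E:transversal}. Once $\mu$ is below $c_0$ on a ray, it therefore keeps decreasing at rate at least $c_0$. Since it stays positive until time $T$,
\begin{equation}\label{E:mu}
\mu_*(t)\ge c_0\min(1,T-t)\ge\frac{c_0}{1+T_1}(T-t).
\end{equation}
Proposition \ref{P:energy} now gives $\cE(t)\le C(T-t)^{-C_0}$, and \eqref{E:coercive} gives $X_m^2\le C\cE/\mu_*$. Thus there is an integer $i_0\ge1$, \emph{independent of $k$}, such that
\[
X_m(t)\le C(T-t)^{1/2-i_0}.
\]
Since $\del_t$ is one of the derivatives $Z$, we have $X_{i-1}(t)\le X_{i-1}(0)+\int_0^tX_i$. Applying this $i_0$ times yields $X_{m-i_0}\le C$ on $[0,T)$.

Set $k_0=i_0+d+4$, so that $m-i_0\ge k+d+2$. By Lemma \ref{L:close}, $\Psi$ is bounded in $C^{k+2}$ and \eqref{E:close} holds. In particular, $\Psi$ is $C^k$ up to $t=T$, and $\|\Psi-\Psi^0\|_{C^k}\le\eta/2$ for small $\delta$.

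Suppose that $\mu_*(T)>0$. Then $w$ is bounded in $C^1$ and $|\delta w|\le r_0/2$. So $w$ extends smoothly to time $T$, and beyond it if $T<T_1$. The same holds for $\phi$, because the existence time for \eqref{E:eikonal} by characteristics is bounded below in terms of the $C^2$ norm of the data. By maximality, $T=T_1$. We conclude that either $T=T_1$ or $\mu_*(T)=0$.

In case (1) we have $\mu\ge c_0$. Hence $T=T_1$, and Proposition \ref{P:energy} gives $\cE(T_1)\le C$. The chain and product rules give $|(\del^Iw)(t,\phi,y)|\le C(\fh+\ell)$ for $|I|\le m$, which proves the claim.

In case (2), \eqref{E:transversal} implies
\[
\min\mu^0(t)\ge2c_0\min(1,T_0-t)\ \ (t\le T_0),\qquad\min\mu^0(t)\le-2c_0(t-T_0)\ \ (t\ge T_0).
\]
Since $\mu_*(T)\ge0$, the second inequality and \eqref{E:close} give $T\le T_0+C\delta^{1/2}<T_1$. So $\mu_*(T)=0$, and the first inequality gives $T\ge T_0-C\delta^{1/2}$. The bounds on $\mu_*$ follow from \eqref{E:mu} and $|\mu_t|\le C_0$. The last assertions follow from \eqref{E:transversal} and $L\mu^0=\kappa\Sigma_\theta$.
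\qed
\medskip

We must show that data satisfying \eqref{E:data} exist. We create them with a force acting at negative times.

\begin{lemma}\label{L:data}
Suppose that Assumption \ref{A:normal} holds with $H=0$ on an interval $[-t_1,T_1]$, and let $\mathcal K$ be a compact neighborhood of $\operatorname{supp}\sigma_0$. If $t_1>0$ is small enough and $k$ is large, there is an $M$ such that, for all small $\delta$, the set of $w(0)\in C_c^\infty$ satisfying \eqref{E:data} is nonempty and open in $H^m$. One of its elements is the value at $t=0$ of a solution with $w(-t_1)=0$ and with a force supported in $[-t_1,0]\times\mathcal K$.
\end{lemma}

\begin{proof}
For small $t_1$, the problem $L\sigma+\kappa\sigma\sigma_z+\gamma\sigma=0$, $\sigma(0)=\sigma_0$, has a smooth solution on $[-t_1,0]$ supported in $\mathcal K$. Let $\sigma^\sharp$ be $\sigma$ multiplied by a function of $t$ that is $0$ near $-t_1$ and $1$ near $0$. Put
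\[
H=L\sigma^\sharp+\kappa\sigma^\sharp\sigma^\sharp_z+\gamma\sigma^\sharp .
\]
This vanishes near both ends of $[-t_1,0]$. The solution of \eqref{E:limit} on this interval, with zero initial profile, has $\Sigma=\sigma^\sharp(t,\phi^0,y)$. Thus $L\mu^0=\kappa\sigma^\sharp_z\mu^0$, and $\mu^0>0$.

The data $w(-t_1)=0$ have vanishing time derivatives of all orders, so case (1) of Theorem \ref{T:normal} applies on $[-t_1,0]$. It gives the first bound in \eqref{E:data} at $t=0$, where the force no longer affects the time derivatives. At $t=0$ we also have
\[
(w-\sigma_0e_1)(\phi,y)=W-\Sigma e_1+\big(\sigma_0(\phi^0,y)-\sigma_0(\phi,y)\big)e_1 .
\]
Since $\mu$ is bounded below, \eqref{E:close} gives the second bound. For fixed $\delta$, the left-hand sides of \eqref{E:data} depend continuously on $w(0)\in H^m$, so the set is open.
\end{proof}

We now bring \eqref{E:general} to normal form. Let $\hat U(t)$ be a solution independent of $x$ on $[-t_1,T_1]$. Let $h(t,y)$ solve
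\[
h_t=\Lambda(\hat U,\xi),\qquad\xi=(1,-\nabla_yh),
\]
with bounded derivatives of all positive orders. Suppose that this eigenvalue is simple. Suppose also that its eigenvector $r(t,y)$, normalized by $r^TA^0r=1$, has bounded derivatives and is uniformly transversal to a fixed hyperplane. The form $\Lambda A^0-A^j\xi_j$ is positive definite on that hyperplane. The Gram-Schmidt process therefore gives an invertible matrix $P(t,y)$, with first column $r$, such that
\[
P^T(A^j\xi_j-\Lambda A^0)P=\sJ .
\]
Substitute $U=\hat U+P\tilde U(t,x^1-h,y)$ and multiply by $P^T$. The resulting system for $\tilde U$ has coefficient matrices
\[
P^TA^0P,\qquad P^T(A^j\xi_j-h_tA^0)P,\qquad P^TA^aP,
\]
and right-hand side $P^T\big(F-A^0\hat U_t-(A^0P_t+A^aP_a)\tilde U\big)$. It satisfies Assumption \ref{A:normal} with $H=0$. Differentiating $r^TA^0r=1$ and $r^TA^ar$, we find
\begin{equation}\label{E:coefficients}
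\begin{gathered}
v^a=r^TA^ar,\qquad\kappa=\del_U\Lambda[r],\\
\gamma=\tfrac12\del_av^a+r^T\big(\del_UA^0[r]\,\hat U_t-\tfrac12\del_UA^0[\hat U_t]\,r-\del_UF[r]\big).
\end{gathered}
\end{equation}

\begin{proposition}\label{P:pulse}
In this setting, suppose that $\kappa$ never vanishes and that $\mu^0$ first vanishes at a time $T_0<T_1$. For small $\delta$, consider the nonempty open set of data
\begin{equation}\label{E:pulse}
\mathring U=\hat U(0)+\delta P(0,y)\,w\big(0,(x^1-h(0,y))/\delta,y\big),
\end{equation}
with $w(0)$ as in Lemma \ref{L:data}. Their solutions satisfy $|U-\hat U|\le C\delta$ and form a shock at a time $T=T_0+O(\delta^{1/2})$. With $\hat\xi=(-h_t,\xi)$,
\begin{equation}\label{E:gradient}
\del_\alpha U=\mu^{-1}\big(\Sigma_\theta\,r\,\hat\xi_\alpha+O(\delta^{1/2})\big)+O(1).
\end{equation}
\end{proposition}

\begin{proof}
Apply case (2) of Theorem \ref{T:normal}, and put $\Phi=h+\delta\phi$ and $\sW=\hat U+\delta PW$. Let $\mathcal B$ be a ball outside which $U=\hat U$ for $t<T$. Then \eqref{E:eikonal} is (S2). We have
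\[
\del_1U=PW_\theta/\mu,\qquad\del_tU=\sW_t-\Phi_t\del_1U,\qquad\del_aU=\sW_a-\Phi_a\del_1U,
\]
so \eqref{E:gradient} follows from \eqref{E:close}. Since $|\Sigma_\theta|\ge C^{-1}$ wherever $\mu\le c_0$, we obtain (S1). At a zero of $\mu(T,\cdot)\ge0$ we have $\nabla_y\mu=0$. Hence $\mu_t=L\mu\le-c_0$ there, which is (S3).
\end{proof}

\noindent\emph{Proof of Theorem \ref{T:general}:}
Apply Proposition \ref{P:pulse} with $\hat U=\bar U$, $h=\Lambda(\bar U,e_1)t$ and $T_1=T_0+1$. Then $v,\kappa,\gamma$ are constant. Along each ray,
\[
\mu^0=1+\kappa\,\del_z\sigma_0\int_0^t\exp(-\gamma t')\,dt',
\]
so $\mu^0$ first vanishes at $T_0$.
\qed
\medskip

We return to fluids.

\begin{lemma}\label{L:fluid}
On $\cP\times\R^3$, the system \eqref{E:fluid} has the form \eqref{E:general}, and its propagation speeds are less than $1$. For $\xi\ne0$ the eigenvalue $\Lambda$ is simple, and its derivative along its eigenvector is a nonzero multiple of $G$. At $\mathbf u=0$,
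\begin{gather*}
\Lambda=c_s|\xi|,\qquad r=\frac{(\cT,\ c_s\xi/|\xi|)}{\sqrt{2c_s^2e}},\\
r^TA^jr=\frac{c_s\xi_j}{|\xi|},\qquad\del_U\Lambda[r]=\frac{|\xi|\,G}{2c_s\sqrt{2c_s^2e}} .
\end{gather*}
\end{lemma}

\begin{proof}
Write a variation of $U$ as $X=(X_s,X_u)$, regarding $X_u$ as a four-vector orthogonal to $u$. Put $X_q=dq[X_s]$ and $X_\perp=X_s-X_q\cT/(c_s^2e)$. The map $X_s\mapsto(X_\perp,X_q)$ is an isomorphism onto $\ker dq\times\R$. The first equation in \eqref{E:fluid} is thus equivalent to
\[
u^\alpha(\del_\alpha s)_\perp=S_\perp,\qquad\frac{u^\alpha\del_\alpha q}{c_s^2e}+\del_\alpha u^\alpha=\frac{dq[S]}{c_s^2e}.
\]
Pair these equations with $X_\perp$ and $X_q$, and pair the momentum equation with $X_u$. The sum is $X^T(A^\alpha\del_\alpha U-F)=0$, where $A^\alpha$ is the symmetric matrix with
\[
X^TA^\alpha X=u^\alpha\Big(|X_\perp|^2+\frac{X_q^2}{c_s^2e}+e\,g(X_u,X_u)\Big)+2X_qX_u^\alpha ,
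\]
and $X^TF=X_\perp\cdot S_\perp+X_q\,dq[S]/(c_s^2e)$.

For a covector $\vartheta\ne0$, put $|\vartheta|_\Delta^2=\Delta^{\alpha\beta}\vartheta_\alpha\vartheta_\beta$. By the Cauchy-Schwarz inequality, $A^\alpha\vartheta_\alpha$ is positive definite when $u\cdot\vartheta>c_s|\vartheta|_\Delta$. This includes every $\vartheta=(1,\xi)$ with $|\xi|\le1$. Hence $A^0>0$ and the speeds are less than $1$.

Similarly, $A^\alpha\vartheta_\alpha$ is negative semidefinite and singular exactly when $u\cdot\vartheta=-c_s|\vartheta|_\Delta$. This characterizes $\vartheta=(-\Lambda,\xi)$. The kernel is then spanned by
\[
X_s=\cT,\qquad X_u^\alpha=-c_s^2\,\Delta^{\alpha\beta}\vartheta_\beta/(u\cdot\vartheta),
\]
and $\vartheta\cdot X_u=-u\cdot\vartheta$. Let $\mathfrak p=(u\cdot\vartheta)^2-c_s^2|\vartheta|_\Delta^2$. As a polynomial in $\vartheta_0$, it has positive leading coefficient and is negative where $u\cdot\vartheta=0$, so its roots are simple. Differentiating $\mathfrak p(U,(-\Lambda,\xi))=0$ along $X$ gives
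\[
\del_{\vartheta_0}\mathfrak p\;\del_U\Lambda[X]=-\cT(c_s^2)|\vartheta|_\Delta^2+2(1-c_s^2)(u\cdot\vartheta)(\vartheta\cdot X_u)=-\frac{(u\cdot\vartheta)^2}{c_s^2}\,G .
\]
At $\mathbf u=0$ we have $u\cdot\vartheta=-c_s|\xi|$, $\del_{\vartheta_0}\mathfrak p=-2c_s|\xi|$ and $X^TA^0X=2c_s^2e$. The stated formulas follow.
\end{proof}

The next proposition places a converging pulse on top of given data.

\begin{proposition}\label{P:focus}
Let $U_*$ be smooth data for \eqref{E:fluid}, with values in $\cP\times\R^3$ and equal to an equilibrium outside a compact set. Suppose that $U_*$ equals a constant $(\hat s,0)$ near the origin, with $G(\hat s)\ne0$. For every $\eps>0$ there is an open subset of $U_*+C_c^\infty(\R^3)$ that meets $U_*+C_c^\infty(B_\eps)$ and has the following properties. Its elements are within $\eps$ of $U_*$ in $C^1$. Their solutions satisfy $|U-U_*|<\eps$ and form a shock at a time $T<\eps$, with $\|\del_\alpha u^\alpha(t)\|_{L^\infty}$ comparable to $(T-t)^{-1}$.
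\end{proposition}

\begin{proof}
Choose $\varrho<\eps$ such that $U_*$ is constant on $B_{4\varrho}$. Let $\hat U(t)=(\hat s(t),0)$, where $\hat s_t=S(\hat s)$ and $\hat s(0)=\hat s$. Choose $t_2<\varrho$ so small that two conditions hold. First, $\hat U$ exists and $G(\hat s(t))\ne0$ for $|t|\le t_2$. Second, $\hat U$ and the solution with data $U_*$ are smooth and stay within $\eps/2$ of their data on $[0,t_2]$. Write $c(t)=c_s(\hat s(t))$.

\emph{The front.} Choose $R_1>0$ so small that $R(t)=R_1-\int_0^tc$ vanishes at a time $t_*<t_2$. We solve
\[
h_t=c(t)\sqrt{1+|\nabla_yh|^2},\qquad h(0,y)=\sqrt{R_1^2+|y|^2}-R_1 .
\]
The gradient $\nabla_yh$ is constant along the characteristics
\[
y=y_0-\big(R_1-R(t)\big)\frac{y_0}{\sqrt{R_1^2+2|y_0|^2}} .
\]
The fraction is the gradient of a convex function of $y_0$ with Hessian at most $1/R_1$. So $y_0\mapsto y$ is a diffeomorphism for $t<t_*$. On compact time intervals before $t_*$, the function $h$ is smooth, with bounded derivatives of positive order. Also, $1\le|\xi|\le\sqrt2$.

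By Lemma \ref{L:fluid}, $r$ is uniformly transversal to the hyperplane $\{X_u^1=0\}$. Moreover, $\kappa$ is bounded away from zero, uniformly for $t<t_*$, and
\[
v=-c(t)\frac{y_0}{\sqrt{R_1^2+2|y_0|^2}} .
\]
Thus $y=0$ is a ray, and $\del_av^a=-2c/R=2R_t/R$ on it. By \eqref{E:coefficients}, $\gamma(t,0)-R_t/R$ is bounded on $[0,t_*)$.

\emph{The profile.} Take any $\sigma_0$ supported in $\{|z|\le1,\ |y|\le\varrho/4\}$ with $\kappa\,\del_z\sigma_0(0,0)<0$. On the ray $\theta=0$, $y=0$,
\[
\del_t\mu^0=\kappa\,\del_z\sigma_0(0,0)\exp\Big(-\int_0^t\gamma\Big)\le-\frac{c_1}{R(t)}
\]
for some $c_1>0$. Since $\int_0^{t_*}dt/R(t)=\infty$, the function $\mu^0$ becomes negative at some time $T_1<t_*$. This holds however small $\sigma_0$ is.

We first fix $\sigma_0$ small in $C^1$, then $T_1$, and finally take $\delta$ small. Proposition \ref{P:pulse} applies. By \eqref{E:data} and \eqref{E:pulse}, the data are within $\eps/2$ of $\hat U(0)$ in $C^1$. For small $t_1$, $\delta$ and $\mathcal K$, the last statement of Lemma \ref{L:data} and the finite propagation speed give one datum $\hat U(0)+U_\flat$ in the open set with $U_\flat\in C_c^\infty(B_\varrho)$. Since $\mathbf u=O(\delta)$, formula \eqref{E:gradient} and Lemma \ref{L:fluid} give
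\[
\del_\alpha u^\alpha=\mu^{-1}\Big(\frac{|\xi|\,\Sigma_\theta}{\sqrt{2e}}+O(\delta^{1/2})\Big)+O(1).
\]
Hence the supremum of $|\del_\alpha u^\alpha|$ is comparable to $(T-t)^{-1}$.

\emph{Gluing.} Let $U_\natural\in C_c^\infty(\R^3)$ be small in $H^m$. Let $U^{(1)},U^{(2)},U^{(3)}$ be the solutions with data
\[
\hat U(0)+U_\flat+U_\natural,\qquad U_*+U_\natural,\qquad\hat U(0)+U_\natural .
\]
The first forms a shock at a time $T<t_2$. The other two are smooth on $[0,t_2]$, by continuous dependence. By finite propagation speed, $U^{(1)}=U^{(3)}$ for $|x|\ge\varrho+t$, and $U^{(2)}=U^{(3)}$ for $|x|\le4\varrho-t$. So the solution with data $U_*+U_\flat+U_\natural$ equals $U^{(1)}$ for $|x|<3\varrho$ and $U^{(2)}$ for $|x|>2\varrho$. The gradient of $U^{(1)}$ is bounded for $|x|\ge2\varrho$. By \eqref{E:gradient}, the zeros of $\mu(T,\cdot)$ therefore lie over $\{|x|\le2\varrho\}$. All the claims follow, with $\mathcal B=B_{3\varrho}$.
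\end{proof}

\noindent\emph{Proof of part 1) of Theorems \ref{T:main} and \ref{T:Euler}:}
Since $\bar U$ is not exceptional, there are states $\hat s$ arbitrarily close to $\bar s$ with $G(\hat s)\ne0$. Fix $\chi_0\in C_c^\infty(B_{R_0})$ equal to $1$ near the origin, and let $U_*=\bar U+\chi_0\,(\hat s-\bar s,0)$. Choose $\hat s$ so that $U_*$ is physical and $\|U_*-\bar U\|_{C^1}<\eps/2$. Apply Proposition \ref{P:focus} with $\min(\eps/2,R_0)$ in place of $\eps$. Then intersect the resulting open set with $\bar U+C_c^\infty(B_{R_0})$.
\qed

\section{Exceptional equilibria}\label{S:exceptional}

We first show that the hypothesis of part 1) is necessary. We then show that large data get around it.

\medskip
\noindent\emph{Proof of part 2) of Theorems \ref{T:main} and \ref{T:Euler}:}
Choose $\eps$ so that $G(s)=0$ whenever $|s-\bar s|\le\eps$. Suppose that a solution with $|U-\bar U|<\eps$ forms a shock. In $\mathcal D$, and by continuity up to $t=T$,
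\[
\Phi_\theta\,(A^0\sW_t+A^a\sW_a-F)+(A^1-\Phi_aA^a-\Phi_tA^0)\sW_\theta=0 .
\]
At a point as in (S3), the first term vanishes. So $\sW_\theta$ is a multiple of the eigenvector of $\Lambda$. Also, $\nabla_y\Phi_\theta=0$ at this point, because $\Phi_\theta(T,\cdot)\ge0$. Differentiating the equation for $\Phi$ in $\theta$ and using Lemma \ref{L:fluid}, we obtain
\[
\del_t\Phi_\theta=\del_U\Lambda[\sW_\theta]=0 .
\]
This contradicts (S3).
\qed

\medskip
\noindent\emph{Proof of Theorem \ref{T:large}:}
Let $\cP_0$ be the connected component of $\cP$ that contains $\bar s$. We claim that $G$ does not vanish identically on $\cP_0$. Otherwise \eqref{E:degenerate} holds there. Fix $n$ close to $\bar n$, and consider the curve of states with this $n$, with $e=e(\bar s)$, and with $\rho$ increasing from $\bar\rho$. It starts in $\cP_0$. While it stays there, $c_s^2=\mathsf a$ is constant along it, so it never leaves $\cP_0$. Along the curve,
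\[
\del_\rho(\zeta/\tau_0)=\del_\rho\mathsf b-n\del_n\mathsf a=2\mathsf a(1-\mathsf a)
\]
is a positive constant. Thus $\zeta/\tau_0$ is unbounded in $\rho$ for every $n$ near $\bar n$, contrary to the hypothesis.

Choose $\hat s\in\cP_0$ with $G(\hat s)\ne0$, and join it to $\bar s$ by a smooth path in $\cP_0$. Following this path in the radial variable, with $\mathbf u=0$, gives physical data $U_*\in\bar U+C_c^\infty(B_{R_0})$ equal to $(\hat s,0)$ near the origin. Proposition \ref{P:focus}, with $\eps<R_0$, completes the proof.
\qed

\end{document}
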